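\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Cp}{\operatorname{Cap}}

\title{The $L^1$ distortion of groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to constant factors, the $L^1$ distortion of the ball of radius $r$ in every nonabelian simply connected nilpotent Lie group and in every not virtually abelian finitely generated group of polynomial growth. It is the value of an extremal problem about caps of convex bodies in the abelianization. In particular it is always at least a constant multiple of $(\log r)^{1/4}$, and no better bound holds for all these groups. This extends Ryoo's quantitative nonembeddability theorem from uniformly convex targets to $L^1$, where rates were known for the Heisenberg groups by the work of Naor and Young.

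We also prove the $L^1$ vertical versus horizontal inequality on every group of step $s$, with the exponent $2s$, which is optimal among groups of that step. This confirms Ryoo's conjecture that some finite exponent works. His further conjectures, that the critical exponent is attained and that the distortion is the corresponding power of $\log r$, are false: in the Engel group the valid exponents form the interval $(3,\infty)$, and the distortion is of order $(\log r/\log\log r)^{1/3}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A finitely generated group of polynomial growth embeds bilipschitzly into $L^1$ only if it is virtually abelian, and a simply connected nilpotent Lie group does so only if it is abelian. This was shown by Cheeger and Kleiner \cite{CK} for the Heisenberg group, and by Eriksson-Bique, Gartland, Le Donne, Naples and Nicolussi-Golo \cite{EGLNN} in general. Our purpose is to find the rate at which the embeddings of large balls degenerate.

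Throughout, $G$ is a nonabelian simply connected nilpotent Lie group of step $s$, with Lie algebra $\g$, identity $e$ and Haar measure $\mu$. We give it a left-invariant Riemannian distance $d_G$ and write $B_r$ for the ball of radius $r$ about $e$. Similarly, $\Gamma$ is a not virtually abelian finitely generated group of polynomial growth, and $B_r^\Gamma$ is a ball in a word metric. By the theorems of Gromov \cite{Gro} and Malcev, $\Gamma$ is quasi-isometric to some $G$ as above. For a metric space $\mathcal M$, we denote by $c_p(\mathcal M)$ the infimum of the bilipschitz distortions of its embeddings into $L^p[0,1]$.

Generalizing work of Lafforgue and Naor \cite{LN} on the Heisenberg group, Ryoo \cite{Ryo} proved that $B_r$ and $B_r^\Gamma$ require distortion of order at least $(\log r)^{1/q}$ in any $q$-uniformly convex space. For $1<p\le2$ his bound is\footnote{We write $P\lesssim Q$ if $P\le CQ$ for a constant $C$, and $P\asymp Q$ if $P\lesssim Q\lesssim P$. Subscripts list the parameters on which $C$ may depend. Dependence on a group includes dependence on the metrics and subspaces fixed on it.} $c_p(B_r)\gtrsim_G\sqrt{(p-1)\log r}$, which says nothing at $p=1$. Our first result covers the endpoint.

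\begin{theorem}\label{thm:quarter}
For all $G$ and $\Gamma$ as above,
\[
c_1(B_r)\gtrsim_G(\log r)^{1/4}\quad\text{and}\quad c_1(B_r^\Gamma)\gtrsim_\Gamma(\log r)^{1/4},\qquad r\ge2.
\]
\end{theorem}

Since $L^p$ embeds isometrically into $L^1$ for $1\le p\le2$, the same bounds hold for $c_p$, uniformly in this range. Naor and Young proved that $c_1(B_r)$ has order $(\log r)^{1/4}$ in the Heisenberg group $\mathbb H^3$ \cite{NY22}, and order $\sqrt{\log r}$ in the higher dimensional Heisenberg groups \cite{NY18}; a small power of $\log r$ had been obtained earlier by Cheeger, Kleiner and Naor \cite{CKN}. Thus the exponent in Theorem \ref{thm:quarter} cannot be raised. A general $G$ need not contain a bilipschitz copy of a Heisenberg group at large scales, and to our knowledge no rate was known even for the Engel group.

Assouad's theorem \cite{Ass} gives $c_1(B_r)\lesssim_G\sqrt{\log r}$. We now locate $c_1(B_r)$ between these two extremes. Let $\g^1=\g$ and $\g^{j+1}=[\g,\g^j]$, and choose subspaces $V_j$ with $\g^j=V_j\oplus\g^{j+1}$. For $Z\in\g$ write $Z=\sum_jZ_j$ with $Z_j\in V_j$, and put $\delta_tZ=\sum_jt^jZ_j$. The space $V=V_1$ generates $\g$. Let $k=\dim V$, and fix a Euclidean norm on $V$ with closed unit ball $\D$.

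A \emph{body} is an origin-symmetric compact convex set with nonempty interior. A body $U\subset V$ is the unit ball of a norm $\|\cdot\|_U$, whose dual norm on $V^*$ is the support function $h_U$. Let
\[
U^{(j)}\coloneqq\operatorname{conv}\{[u_1,[u_2,\dots,[u_{j-1},u_j]]]:u_1,\dots,u_j\in U\}\subset\g^j,
\]
and let $U^{[j]}$ be its projection to $V_j$ along $\g^{j+1}$, which is a body in $V_j$. Set
\[
|Z|_U\coloneqq\max_{1\le j\le s}\|Z_j\|_{U^{[j]}}^{1/j},\qquad\text{so that}\qquad|\delta_tZ|_U=t|Z|_U=|Z|_{U/t}\quad(t>0).
\]

\begin{definition}
For a body $K\subset V$, a nonzero $\xi\in V^*$ and $\tau>0$, put
\[
\Cp(K,\xi,\tau)\coloneqq\{p\in K:\xi(p)\ge(1-\tau)h_K(\xi)\},\qquad
W(K,\xi,\tau)\coloneqq\frac{\Cp(K,\xi,\tau)-\Cp(K,\xi,\tau)}{\tau}.
\]
For $N\ge1$ and $Z\in\g$ define, with the infimum taken over bodies,
\[
\Psi_N(Z)\coloneqq\inf_{K\subset\D}\ \sup_{\xi\ne0}|Z|_{W(K,\xi,1/N)},\qquad
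\Theta_G(N)\coloneqq\sup_{Z\ne0}\frac{|Z|_\D}{\Psi_N(Z)}.
\]
\end{definition}

Up to constant factors, $\Theta_G$ depends only on the graded Lie algebra associated with $\g$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $G$, and every $\Gamma$ quasi-isometric to $G$,
\[
c_1(B_r)\asymp_G\Theta_G(\log_2r)\quad\text{and}\quad c_1(B_r^\Gamma)\asymp_{\Gamma,G}\Theta_G(\log_2r),\qquad r\ge2.
\]
\end{theorem}

Theorem \ref{thm:quarter} comes from the choice $K=\D$. We do not have a closed form for $\Theta_G$ in general, but we can evaluate it in examples, and it need not be a power. The model filiform group of step $s$ has a Lie algebra with basis $X,Y_1,\dots,Y_s$, whose only nonzero brackets are $[X,Y_j]=Y_{j+1}$ for $j<s$. The case $s=3$ is the Engel group.

\begin{theorem}\label{thm:engel}
If $G$ is the model filiform group of step $s\ge3$, then
\[
c_1(B_r)\asymp_G\left(\frac{\log r}{\log\log r}\right)^{1/3},\qquad r\ge3.
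\]
The same holds for the balls in any lattice of $G$.
\end{theorem}

\noindent{\bf Roadmap.} Subsection \ref{subsec:vh} states our vertical versus horizontal inequalities. Subsection \ref{subsec:method} states the two results from which everything else follows, Theorems \ref{thm:cap} and \ref{thm:embed}. After preliminaries in Section \ref{sec:prelim}, these are proved in Sections \ref{sec:cap} and \ref{sec:embed}. Section \ref{sec:derive} derives the general statements, and Section \ref{sec:examples} treats the examples.

\subsection{Vertical versus horizontal inequalities}\label{subsec:vh}

We view elements of $\g$ as left-invariant vector fields. For $f:G\to\R$, let $\nabla f(x)\in V^*$ be the functional $X\mapsto Xf(x)$, and let $\Delta_gf(x)=f(xg)-f(x)$. Given $0\ne v\in\g^s$, Ryoo \cite[Subsection 1.6]{Ryo} asked for which $q\in[1,\infty)$ one has\footnote{In \cite{Ryo} the gradient is taken along an arbitrary bracket-generating subspace. Such a subspace contains a valid choice of $V$, so our inequalities imply the ones asked for there. Our counterexamples also apply to every such gradient, because Lemma \ref{lem:scalar} controls all first derivatives.}
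\begin{equation}\label{eq:vh}
\left(\int_0^\infty\left(\frac{\|\Delta_{\exp(tv)}f\|_1}{t^{1/s}}\right)^q\frac{dt}t\right)^{1/q}\lesssim_{G,v,q}\|\nabla f\|_1,\qquad f\in C_c^\infty(G).
\end{equation}
Let $q_G$ be the infimum of these $q$ over all $v$. He conjectured that $q_G$ is finite, that the infimum is attained, and that $c_1(B_r)\asymp_G(\log r)^{1/q_G}$. For the Heisenberg groups all three statements are true by \cite{NY18,NY22}. We prove the first one in general, and allow noncentral directions as well.

\begin{theorem}\label{thm:vh}
Let $2\le j\le s$ and let $v$ lie in the linear span of $\D^{(j)}$. Then
\[
\left(\int_0^\infty\left(\frac{\|\Delta_{\exp(tv)}f\|_1}{t^{1/j}}\right)^{2j}\frac{dt}t\right)^{1/(2j)}\lesssim_{G,v}\|\nabla f\|_1,\qquad f\in C_c^\infty(G).
\]
In particular, \eqref{eq:vh} holds with $q=2s$ for every $v\in\g^s$.
\end{theorem}

For a given group and direction, the critical exponent can be read off from $\Psi_N$.

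\begin{theorem}\label{thm:exponent}
Let $0\ne v\in\g^s$ and $1\le q<\infty$. If \eqref{eq:vh} holds, then $\sup_NN^{1/q}\Psi_N(v)<\infty$. Conversely, if this supremum is finite, then \eqref{eq:vh} holds for every exponent greater than $q$.
\end{theorem}

\begin{corollary}\label{cor:exponents}
For every $0\ne v\in\g^s$, the set of exponents for which \eqref{eq:vh} holds is $(3,\infty)$ if $G$ is the Engel group, and is $[2s,\infty)$ if $G$ is the free metabelian nilpotent group of rank $2$ and step $s$.
\end{corollary}

So the bound $q_G\le2s$ is optimal in every step, and the Engel group refutes the second and third conjectures. By Theorem \ref{thm:quarter}, the metabelian examples with $s\ge3$ violate the third conjecture even by a power of $\log r$.

\subsection{An inequality for caps and a matching embedding}\label{subsec:method}

For a body $U\subset V$, let $d_U(x,y)$ be the infimum of the durations of piecewise smooth paths from $x$ to $y$ whose velocity, left-translated to $e$, stays in $U$. This is a left-invariant Carnot--Carath\'eodory distance, and $d_{tU}=d_U/t$.

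\begin{theorem}\label{thm:cap}
Let $K\subset V$ be a body. For $1\le n\le N$ let $\tau_n,\rho_n>0$ and $g_n\in G$ satisfy $\sum_n\tau_n\le1$, $\rho_{n+1}\le\rho_n/2$, and
\[
d_{W(K,\xi,\tau_n)}(e,g_n)\le\tau_n\rho_n\qquad\text{for all }\xi\ne0.
\]
Then every $f\in C_c^\infty(G)$ satisfies
\[
\sum_{n=1}^N\frac{\|\Delta_{g_n}f\|_1}{\rho_n}\lesssim_{k,s}\int_Gh_K(\nabla f)\,d\mu.
\]
\end{theorem}

\begin{theorem}\label{thm:embed}
There is $C=C(G)$ such that for every integer $N\ge1$ there is a $1$-Lipschitz map $F:(G,d_\D)\to L^1$ with
\[
\|F(x\exp Z)-F(x)\|_1\ge\frac{\Psi_N(Z)}C\qquad\text{whenever }x\in G\text{ and }CN^{2s+1}\le|Z|_\D\le2^N.
\]
\end{theorem}

The proofs use neither corona decompositions nor the results of \cite{NY18,NY22}, which they recover (Remark \ref{rem:heis}). For Theorem \ref{thm:cap} we construct, one scale at a time, a bounded horizontal vector field with prescribed divergence. Suppose that $K=\D$ and $\tau_n=1/N$. By the Pythagorean theorem, a vector stays bounded through $N$ steps if each step has size $1/N$ in the radial direction and size $1/\sqrt N$ in the orthogonal directions. The allowed steps form a thin body, which depends on the current value of the field, and we solve the next divergence equation in the Carnot--Carath\'eodory geometry of that body. This costs nothing, because all these geometries are quotients of essentially the same one on a free nilpotent group. For Theorem \ref{thm:embed} we run the dual process, in which the gradient of a random function is a martingale.

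Several ideas here are borrowed. Keeping a multiscale sum bounded by making each new term nearly orthogonal to the partial sum goes back to Uchiyama \cite{Uch}, and was used on $\mathbb H^3$ by Tao \cite{Tao}. Nonlinear constructions of bounded solutions of divergence equations are due to Bourgain and Brezis \cite{BB}. Anisotropic pieces adapted to the function, and embeddings made of layers of anisotropic bumps, are central to \cite{NY22}. The link between $L^1$ estimates for derivatives and martingales is familiar from Ornstein's non-inequality \cite{Orn}. The convex geometry we need is that of caps and Macbeath regions \cite{ELR}.

\section{Preliminaries: uniform Carnot--Carath\'eodory geometry and caps}\label{sec:prelim}

In this section and the next, implicit constants depend only on $k$ and $s$ unless indicated otherwise. In particular they do not depend on the bodies involved. We write $U\approx_LU'$ if $L^{-1}U\subset U'\subset LU$. Open $d_U$-balls are denoted by $B_U(x,r)$, and $B_U(r)=B_U(e,r)$. Integration along a path and the right-invariance of $\mu$ give
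\begin{equation}\label{eq:path}
\int_E|\Delta_gf|\,d\mu\le r\int_{E\cdot B_U(r)}h_U(\nabla f)\,d\mu,\qquad g\in B_U(r),\ f\in C^\infty(G),
\end{equation}
for measurable $E\subset G$.

\subsection{Lifting to the free group}

Let $\tilde G$ be the simply connected free nilpotent group of step $s$ generated by $V$, and let $\pi:\tilde G\to G$ be the surjective homomorphism whose differential is the identity on $V$. Paths lift with the same velocity, so $B_U(r)$ is the image of the corresponding ball $\tilde B_U(r)$. Every element of $GL(V)$ extends to an automorphism of $\tilde G$. Hence, by John's theorem, \emph{in any statement about $\tilde G$ alone we may assume that $\D\subset U\subset\sqrt k\,\D$.} Part (1) of the next lemma also appears in \cite{EGS}, for ellipsoids $U$.

\begin{lemma}\label{lem:uniform}
Let $U\subset V$ be a body and $r>0$.
\begin{enumerate}
\item $\mu(B_U(2r))\lesssim\mu(B_U(r))$.
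\item There is a smooth $\beta_U:G\to[0,1]$, equal to $1$ on $B_U(1)$ and compactly supported in $B_U(2)$, with $|X\beta_U|+|XY\beta_U|\lesssim1$ for $X,Y\in U$.
\item Let $P(r)=\sum_jr^jU^{(j)}$. Then $\exp P(r/C)\subset B_U(r)\subset\exp P(Cr)$ with $C=C(k,s)$.
\item If $U\approx_\Lambda\D$, then $d_U(e,\exp Z)+\Lambda^{2s}\asymp_G|Z|_U+\Lambda^{2s}$ for all $Z\in\g$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $\tilde G$, both $\tilde B_\D(r)$ and $\exp\sum_jr^j\D^{(j)}$ are dilates of fixed bounded neighborhoods of the identity. So (3) holds in $\tilde G$, and $\tilde B_U(2r)$ is covered by $O(1)$ left translates of $\tilde B_U(r)$. Applying $\pi$ gives (1) and (3).

For (2), take a smooth probability density $\phi$ supported in $\tilde B_U(1/4)$ whose first and second right-invariant derivatives along $U$ have $L^1$ norm $O(1)$. Put $\beta_U(x)=\int_{\tilde G}\1_{B_U(3/2)}(x\pi(b))\phi(b)\,db$. Left-invariant derivatives of $\beta_U$ become right-invariant derivatives of $\phi$.

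For (4), let $P'(r)=\sum_jr^jU^{[j]}=\{Z:|Z|_U\le r\}$, with $r\ge1$. An element of $r^jU^{(j)}$ differs from its projection to $V_j$ by a vector in $\g^{j+1}$ of length $O_G(r^j\Lambda^s)$. On the other hand, $P'(r)$ contains a ball of $\g^{j+1}$ of radius $\gtrsim_Gr^{j+1}\Lambda^{-s}$. So for $r\ge C(G)\Lambda^{2s}$ we have $P(r)\subset\frac32P'(r)$ and $P'(r)\subset P(r)+\frac12P'(r)$. Comparing support functions, the second inclusion gives $\frac12P'(r)\subset P(r)$. Now apply (3).
\end{proof}

A \emph{field} is a bounded measurable map $y:G\to V$ with compact support. Its divergence is the distribution given by $\langle\dv y,f\rangle=-\int\nabla f(y)\,d\mu$. The next lemma replaces a field by a smooth field and a small one, without changing the divergence.

\begin{lemma}\label{lem:smooth}
For $\eta>0$ there is $C_\eta=C(\eta,k,s)$ with the following property. Let $y$ be a field vanishing outside $B_U(z,3\rho)$, with $\|y\|_U\le1$ and $\rho|\dv y|\le1$. Then there are fields $u,w$ vanishing outside $B_U(z,4\rho)$, with $u$ smooth, such that $\dv y=\dv u+\dv w$ and, pointwise,
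\[
\|u\|_U\le1,\qquad\rho\|Xu\|_U\le C_\eta\ \ (X\in U),\qquad\|w\|_U\le\eta,\qquad\rho|\dv w|\le2.
\]
\end{lemma}

\begin{proof}
Translating, and replacing $(U,y)$ by $(\rho U,\rho y)$, we may assume $z=e$ and $\rho=1$. Let $0<\sigma<1/4$. Choose a smooth probability density $\phi$ on $\tilde G$, supported so close to the identity that $\tilde d_U(x,bx)<\sigma$ for all $x\in\tilde B_U(4)$ and $b\in\operatorname{supp}\phi$. After normalizing $U$, this choice depends only on $\sigma,k,s$. Put
\[
u(x)=\int_{\tilde G}y(\pi(b)^{-1}x)\phi(b)\,db.
\]
Then $\|u\|_U\le1$ and $u$ vanishes outside $B_U(3+\sigma)$. Also $|\dv u|\le1$, since divergence commutes with left translations. For $x\in\tilde G$ we have $u(\pi(x))=\int y(\pi(b))\phi(xb^{-1})\,db$. Thus $u$ is smooth, and differentiation at the points $x\in\tilde B_U(4)$ gives $\|Xu\|_U\le C(\sigma,k,s)$ for $X\in U$.

Let $g\in\pi(\operatorname{supp}\phi)$ and $x\in B_U(3)$. Since $B_U(x,\sigma)\subset B_U(gx,2\sigma)$, every smooth $f$ satisfies
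\[
|f(x)-f(gx)|\le\frac1{\mu(B_U(\sigma))}\int_{B_U(2\sigma)}\big(|\Delta_hf(x)|+|\Delta_hf(gx)|\big)\,d\mu(h).
\]
Integrate in $x$, and use \eqref{eq:path} and Lemma \ref{lem:uniform}(1). We obtain
\[
\left|\int\nabla f(y-u)\,d\mu\right|
=\left|\iint\big(f(x)-f(\pi(b)x)\big)\dv y(x)\,\phi(b)\,d\mu(x)\,db\right|
\lesssim\sigma\int_{B_U(4)}h_U(\nabla f)\,d\mu.
\]
By the Hahn--Banach theorem in $L^1(B_U(4);(V^*,h_U))$, there is a field $w$ vanishing outside $B_U(4)$ with $\dv w=\dv(y-u)$ and $\|w\|_U\lesssim\sigma$. Take $\sigma$ small.
\end{proof}

We also need a version of H\"ormander's covering lemma for slowly varying metrics \cite[Section 1.4]{Hor}.

\begin{lemma}\label{lem:cover}
Let $\rho>0$, and let $U(x)$, $x\in G$, be bodies such that
\begin{equation}\label{eq:slow}
d_{U(x)}(x,x')<4\rho\quad\Longrightarrow\quad U(x')\approx_4U(x).
\end{equation}
For every compact $E\subset G$ there are finitely many points $z_i$ such that the balls $B_{U(z_i)}(z_i,\rho)$ cover $E$, while each point of $G$ lies in $O(1)$ of the balls $B_{U(z_i)}(z_i,4\rho)$. Moreover, the functions $\beta_i(x)=\beta_{\rho U(z_i)}(z_i^{-1}x)$ satisfy
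\[
\rho|X\beta_i(x)|+\rho^2|XY\beta_i(x)|\lesssim1,\qquad X,Y\in U(x).
\]
\end{lemma}

\begin{proof}
Call a set $\{z_i\}$ separated if the balls $B_{U(z_i)}(z_i,\rho/17)$ are disjoint. Fix such a set and $x\in G$, and consider the indices with $x\in B_{U(z_i)}(z_i,4\rho)$. For them $U(z_i)\approx_4U(x)$, so the balls $B_{U(x)}(z_i,\rho/68)$ are disjoint and lie in $B_{U(x)}(x,17\rho)$. By Lemma \ref{lem:uniform}(1) there are $O(1)$ such indices.

These include all indices with $z_i\in B_{U(x)}(x,\rho)$. So, by compactness, the separated subsets of $E$ have bounded size. Take a maximal one. For $x\in E$, the ball $B_{U(x)}(x,\rho/17)$ meets some $B_{U(z_i)}(z_i,\rho/17)$. Then $U(x)\subset16U(z_i)$, whence $d_{U(z_i)}(z_i,x)<\rho$. The last assertion follows from Lemma \ref{lem:uniform}(2) and \eqref{eq:slow}.
\end{proof}

\subsection{Caps}

\begin{lemma}\label{lem:caps}
Let $K$ be a body, $h=h_K$, $\xi\ne0$, $0<\tau\le1$ and $W=W(K,\xi,\tau)$.
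\begin{enumerate}
\item If $\tau'\ge\tau$, then $W(K,\xi,\tau')\subset W\subset\frac{\tau'}\tau W(K,\xi,\tau')$. In particular $K\subset W\subset\frac2\tau K$.
\item If $K=\sum_n\alpha_nK_n$ with $\alpha_n\ge0$, then $W\supset\sum_n\alpha_nW(K_n,\xi,\tau)$.
\item If $\eta\in V^*$ satisfies $h_W(\eta)\le\kappa h(\xi)$ with $\kappa\le\frac12$, then
\[
\tfrac12h(\xi)\le h(\xi+\eta)\le\tfrac32h(\xi),\qquad
\frac{h(\xi+\eta)+h(\xi-\eta)}2\le(1+\kappa\tau)h(\xi),\qquad
W(K,\xi+\eta,\tau)\approx_4W.
\]
\item If $\tau\le\frac12$ and $K'$ is a body with $(1-\tau)K\subset K'\subset K$, then $W\subset4W(K',\xi,\tau)$.
\item The centroid $c_\xi$ of $\Cp(K,\xi,\tau)$ satisfies $c_\xi+\frac\tau{k+1}W\subset K$.
\item If $\|p\|_K<1-\tau$, then $p+\frac\tau{(k+1)^2}W(K,\xi',\tau)\subset K$ for some $\xi'\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize $h(\xi)=1$, and choose $p_0\in K$ with $\xi(p_0)=1$. The $\tau$-cap lies in the $\tau'$-cap, and contains the image of the $\tau'$-cap under the homothety with center $p_0$ and ratio $\tau/\tau'$. This gives (1), since $W(K,\xi,2)=K$. Part (2) holds because a sum of caps lies in the cap of the sum.

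The first claim in (3) follows from $K\subset W$. For $p\in K$ let $t=\xi(p_0-p)$. By (1) we have $p_0-p\in\max\{t,\tau\}W$, so $|\eta(p_0-p)|\le\kappa\max\{t,\tau\}$. With $\xi'=\xi+\eta$ this gives $\xi'(p_0-p)\ge-\kappa\tau$, that is,
\[
\xi'(p_0)\le h(\xi')\le\xi'(p_0)+\kappa\tau.
\]
Averaging over $\pm\eta$ gives the second claim. Moreover, $t'=h(\xi')-\xi'(p)$ satisfies
\[
t-\tfrac12\max\{t,\tau\}\le t'\le t+\tfrac12\max\{t,\tau\}+\tfrac12\tau.
\]
Hence $\Cp(K,\xi,\tau)\subset\Cp(K,\xi',4\tau)$ and $\Cp(K,\xi',\tau)\subset\Cp(K,\xi,3\tau)$, and (1) gives the third claim. Part (4) follows from (1) and the inclusion $(1-\tau)\Cp(K,\xi,\tau)\subset\Cp(K',\xi,2\tau)$.

A $k$-dimensional compact convex set $C$ with centroid $c$ satisfies $c-C\subset k(C-c)$, by a classical theorem of Minkowski and Radon. So $C-C\subset(k+1)(C-c)$, which gives (5). For (6), note that $\xi'(c_{\xi'})\ge(1-\tau)h(\xi')$ for all $\xi'\ne0$. So the closed convex hull of the centroids contains $(1-\tau)K$, and their convex hull contains the interior point $p$. By Carath\'eodory's theorem, $p$ is a convex combination of centroids in which one has weight at least $1/(k+1)$. Apply (5) to that centroid.
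\end{proof}

We record that, by Lemma \ref{lem:caps}(1),
\begin{equation}\label{eq:trivial}
\frac{|Z|_\D}{2N}\le\Psi_N(Z)\le|Z|_\D,\qquad
\Theta_G(N)\le\Theta_G(N')\le\frac{N'}N\Theta_G(N)\quad(N\le N').
\end{equation}
Also, since the base of a $\tau$-cap of $\D$ has radius at least $\sqrt\tau$,
\begin{equation}\label{eq:round}
W(\D,\xi,\tau)\supset\D\cup\tau^{-1/2}(\D\cap\ker\xi),\qquad0<\tau\le1.
\end{equation}

\section{Proof of Theorem \ref{thm:cap}: a bounded field with prescribed divergence}\label{sec:cap}

Fix $f\in C_c^\infty(G)$. We will construct a field with values in $3K$ whose pairing with $\nabla f$ is a constant multiple of the sum to be estimated. Let $Q=Q(k,s)$ be a large constant, to be chosen at the end. Splitting the indices into $O(\log Q)$ residue classes, we may assume that $\rho_{n+1}\le\rho_n/Q$.

\subsection{Step 1: The allowed increments}

Put $t_n=\sum_{m\ge n}2^{n-m}\tau_m$ and $\lambda_n=1+t_1+\dots+t_n$, with $\lambda_0=1$. Then $t_n\ge\tau_n$, $t_{n+1}\le2t_n$ and $\lambda_n\le3$. For $p\in\lambda_{n-1}K$ consider the Macbeath region
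\[
M_n(p)\coloneqq\{u\in V:p\pm u\in\lambda_nK\},
\]
which is a body. It has the following two stability properties:
\begin{align}
\tfrac12M_n(p)\subset M_n(p')\subset\tfrac32M_n(p)&\qquad\text{if }p,p'\in\lambda_{n-1}K\text{ and }p'\in p+\tfrac12M_n(p),\label{eq:M1}\\
M_n(p)\subset M_{n+1}(p)\subset3M_n(p)&\qquad\text{if }p\in\lambda_{n-1}K.\label{eq:M2}
\end{align}
The left inclusions are immediate. For the right inclusion in \eqref{eq:M1}, write $p'=p+m/2$ with $m\in M_n(p)$, and use $p\pm\frac23u=\frac23(p'\pm u)+\frac13(p-m)$. For the one in \eqref{eq:M2}, use $p\pm\frac13u=\frac23p+\frac13(p\pm u)$ and $\frac23\lambda_{n-1}+\frac13\lambda_{n+1}\le\lambda_n$.

If $p\in\lambda_{n-1}K$, then $\|p/\lambda_n\|_K<1-\tau_n/4$. By parts (6) and (1) of Lemma \ref{lem:caps}, $M_n(p)$ contains $\frac{\tau_n}{4(k+1)^2}W(K,\xi,\tau_n)$ for some $\xi$. So, after multiplying all the $\rho_n$ by $5(k+1)^2$, the hypothesis of the theorem gives
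\begin{equation}\label{eq:reach}
d_{M_n(p)}(e,g_n)<\rho_n,\qquad p\in\lambda_{n-1}K.
\end{equation}

\subsection{Step 2: The induction hypothesis}

Let $a=a(k,s)\in(0,1)$ be a small constant. Starting from $p_0=w_0=0$, we construct smooth fields $p_n$ and fields $w_n$. At the start of stage $n\in\{1,\dots,N\}$ we assume that $p_{n-1}$ takes values in $\lambda_{n-1}K$ and that, with $U_n(x)\coloneqq M_n(p_{n-1}(x))$,
\begin{gather}
\rho_n\|Xp_{n-1}(x)\|_{U_n(x)}\le\tfrac1{40},\qquad X\in U_n(x),\label{eq:H1}\\
\|w_{n-1}(x)\|_{U_n(x)}\le a,\qquad\rho_n|\dv w_{n-1}|\le a,\label{eq:H2}\\
\int\nabla f(p_{n-1}+w_{n-1})\,d\mu=a\sum_{m<n}\frac{\|\Delta_{g_m}f\|_1}{\rho_m}.\label{eq:H3}
\end{gather}
These hold trivially for $n=1$.

We claim that $U_n(\cdot)$ satisfies \eqref{eq:slow} with $\rho=\rho_n$. Follow a path from $x$ with velocity in $U_n(x)$ for a time less than $4\rho_n$. As long as the current point $x'$ satisfies $\|p_{n-1}(x')-p_{n-1}(x)\|_{U_n(x)}\le\frac12$, we have $U_n(x')\approx_2U_n(x)$ by \eqref{eq:M1}. By \eqref{eq:H1}, $p_{n-1}$ then moves with speed at most $1/(10\rho_n)$ in the norm $\|\cdot\|_{U_n(x)}$. Its displacement is at most $\frac25<\frac12$, so by continuity the condition holds along the whole path. This proves the claim.

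\subsection{Step 3: The construction at one scale}

Let $\epsilon=\operatorname{sign}(\Delta_{g_n}f)$, with $\operatorname{sign}0=0$. Apply Lemma \ref{lem:cover} to a compact set $E$ containing the supports of $\epsilon$ and $w_{n-1}$. Write $U^i=U_n(z_i)$ and $\chi_i=\beta_i\prod_{l<i}(1-\beta_l)$. Then $\sum_i\chi_i=1$ on $E$. By bounded overlap, $\rho_n|X\chi_i(x)|\lesssim1$ for $X\in U_n(x)$.

By \eqref{eq:reach} there is a path $\gamma_i:[0,\rho_n]\to G$ from $e$ to $g_n$ with velocity $\dot\gamma_i(t)\in U^i$. Define
\[
\zeta_i(x)=\frac1{\rho_n}\int_0^{\rho_n}(\chi_i\epsilon)\big(x\gamma_i(t)^{-1}\big)\,\dot\gamma_i(t)\,dt.
\]
This field takes values in $U^i$ and vanishes outside $B_{U^i}(z_i,3\rho_n)$. By the right-invariance of $\mu$, every test function $\varphi$ satisfies
\begin{equation}\label{eq:zeta}
\int\nabla\varphi(\zeta_i)\,d\mu=\frac1{\rho_n}\int\chi_i\epsilon\,\Delta_{g_n}\varphi\,d\mu.
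\end{equation}
In particular $\rho_n|\dv\zeta_i|\le2$.

Let $y_i=\chi_iw_{n-1}+a\zeta_i$. Since $\dv(\chi_iw_{n-1})=\chi_i\dv w_{n-1}+\nabla\chi_i(w_{n-1})$, it follows from \eqref{eq:H2} that $\|y_i\|_{U^i}\lesssim a$ and $\rho_n|\dv y_i|\lesssim a$. Apply Lemma \ref{lem:smooth}, with a parameter $\eta$, to a suitable multiple of each $y_i$, and sum over $i$. The balls $B_{U^i}(z_i,4\rho_n)$ have bounded overlap, and $U_n(x)\approx_4U^i$ on the $i$th ball. We thus obtain a smooth field $u$ and a field $w_n$ with $\dv(u+w_n)=\dv\sum_iy_i$ and
\begin{equation}\label{eq:new}
\|u\|_{U_n(x)}\le C_1a,\qquad\rho_n\|Xu\|_{U_n(x)}\le C_1C_\eta a,\qquad\|w_n\|_{U_n(x)}\le C_1\eta a,\qquad\rho_n|\dv w_n|\le C_1a
\end{equation}
at each point $x$, for $X\in U_n(x)$. Here $C_1=C_1(k,s)\ge1$ does not depend on $a$, $\eta$ or $Q$. Set $p_n=p_{n-1}+u$. By \eqref{eq:zeta} with $\varphi=f$, the identity \eqref{eq:H3} holds with $n+1$ in place of $n$.

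\subsection{Step 4: Closing the induction}

Choose $a=\eta=1/(2C_1)$. Then $u(x)\in\frac12U_n(x)$ and $w_n(x)\in\frac a2U_n(x)$. So both $p_n$ and $p_n+w_n$ take values in $\lambda_nK$. If $n<N$, then \eqref{eq:M1} and \eqref{eq:M2} give
\[
\tfrac12U_n(x)\subset U_{n+1}(x)\subset\tfrac92U_n(x).
\]
Therefore, by \eqref{eq:H1} and \eqref{eq:new}, we have for $X\in U_{n+1}(x)$
\[
\rho_{n+1}\|Xp_n(x)\|_{U_{n+1}(x)}\le\frac9Q\Big(\frac1{40}+C_\eta\Big),\qquad
\|w_n(x)\|_{U_{n+1}(x)}\le a,\qquad
\rho_{n+1}|\dv w_n|\le\frac{C_1a}Q.
\]
For $Q$ large in terms of $k$ and $s$, these give \eqref{eq:H1} and \eqref{eq:H2} for stage $n+1$. After stage $N$, the field $p_N+w_N$ takes values in $3K$, and so
\[
a\sum_{n=1}^N\frac{\|\Delta_{g_n}f\|_1}{\rho_n}=\int\nabla f(p_N+w_N)\,d\mu\le3\int h_K(\nabla f)\,d\mu.
\]
This proves Theorem \ref{thm:cap}.\qed

\section{Proof of Theorem \ref{thm:embed}: random bumps and convex peeling}\label{sec:embed}

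\subsection{Step 1: A martingale of gradients}

We first attach a random function to any slowly decreasing sequence of bodies.

\begin{proposition}\label{prop:bumps}
Let $\tau_0,\dots,\tau_{N-1}\in(0,\frac12]$ have consecutive ratios in $[\frac12,2]$. Let $K_0,\dots,K_N$ be bodies with $(1-\tau_n)K_n\subset K_{n+1}\subset K_n$, and write $h_n=h_{K_n}$. Let $\rho_n=2^{21n}\rho_0>0$, $0<\kappa\le\frac12$, $0\ne\xi^*\in V^*$, and let $E\subset G$ be compact.

There are random smooth functions $f_N,\dots,f_0$ on $G$, defined on a finite probability space, whose gradients vanish nowhere, with $\nabla f_N=\E\nabla f_0=\xi^*$, and with the following property. For $0\le n<N$ put
\[
W_n(x)=W(K_n,\nabla f_{n+1}(x),\tau_n),\qquad H_n(x)=h_n(\nabla f_{n+1}(x)).
\]
Then
\begin{align}
\E\,h_n(\nabla f_n(x))&\le(1+\kappa\tau_n)\,\E H_n(x),&&x\in G,\label{eq:cost}\\
\E|\Delta_gf_0(x)|&\gtrsim_{k,s}\kappa\rho_n\,\E\big[H_n(x)\1_{\{d_{W_n(x)}(e,g)\ge12\rho_n\}}\big],&&x\in E,\ g\in G.\label{eq:gain}
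\end{align}
\end{proposition}

\begin{proof}
Let $f_N(\exp Z)=\xi^*(Z_1)$. This is a homomorphism with constant gradient $\xi^*$. We proceed by downward induction, maintaining for every outcome the bound
\begin{equation}\label{eq:J}
\rho_n|XYf_{n+1}(x)|\le2^{-10}H_n(x),\qquad x\in G,\ X,Y\in W_n(x).
\end{equation}
It is trivial for $n=N-1$.

Condition on $f_N,\dots,f_{n+1}$. Follow a path from $x$ with velocity in $W_n(x)$ for a time less than $4\rho_n$. As long as the current point $x'$ satisfies $h_{W_n(x)}(\nabla f_{n+1}(x')-\nabla f_{n+1}(x))\le\frac12H_n(x)$, Lemma \ref{lem:caps}(3) gives
\begin{equation}\label{eq:Wslow}
W_n(x')\approx_4W_n(x),\qquad\tfrac12H_n(x)\le H_n(x')\le\tfrac32H_n(x).
\end{equation}
By \eqref{eq:J}, the gradient then moves with speed at most $24\cdot2^{-10}H_n(x)/\rho_n$ in the norm $h_{W_n(x)}$. Since $96\cdot2^{-10}<\frac12$, the relations \eqref{eq:Wslow} hold along the whole path.

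We may therefore apply Lemma \ref{lem:cover} to $W_n(\cdot)$, $\rho_n$ and $E$. With new independent uniform signs $\sigma_i$, define
\[
f_n=f_{n+1}+\varphi,\qquad\varphi=a\kappa\rho_n\sum_i\sigma_iH_n(z_i)\beta_i.
\]
If $a=a(k,s)>0$ is small, then bounded overlap and \eqref{eq:Wslow} give
\[
|X\varphi(x)|\le\kappa H_n(x),\qquad\rho_n|XY\varphi(x)|\le\kappa H_n(x),\qquad X,Y\in W_n(x).
\]
Since $\varphi$ is symmetrically distributed, Lemma \ref{lem:caps}(3) yields \eqref{eq:cost}, and also $h_n(\nabla f_n(x))\ge\frac12H_n(x)>0$. If $n\ge1$, it follows that $H_{n-1}\ge\frac12H_n$, and parts (4), (1) and (3) of Lemma \ref{lem:caps} give in turn
\[
W_{n-1}(x)\subset4W(K_n,\nabla f_n(x),\tau_{n-1})\subset8W(K_n,\nabla f_n(x),\tau_n)\subset32W_n(x).
\]
So for $X,Y\in W_{n-1}(x)$ we have $\rho_{n-1}|XYf_n(x)|\le2^{-21}\cdot32^2H_n(x)\le2^{-10}H_{n-1}(x)$. This is \eqref{eq:J} for $n-1$.

The sequence $f_N,\dots,f_0$ is a martingale, so $\E\nabla f_0=\xi^*$ and $\E|\Delta_gf_0(x)|\ge\E|\Delta_gf_n(x)|$. Given $x\in E$, choose $i$ with $x\in B_{W_n(z_i)}(z_i,\rho_n)$, so that $\beta_i(x)=1$. If $d_{W_n(x)}(e,g)\ge12\rho_n$, then $d_{W_n(z_i)}(x,xg)\ge3\rho_n$, so $\beta_i(xg)=0$. In that case the coefficient of $\sigma_i$ in $\Delta_gf_n(x)$ has absolute value $a\kappa\rho_nH_n(z_i)\ge\frac23a\kappa\rho_nH_n(x)$. Averaging first over $\sigma_i$ proves \eqref{eq:gain}.
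\end{proof}

\subsection{Step 2: Reduction to an averaged estimate}

In the rest of this section, constants depend only on $G$. Let $\mathcal P$ be the set of left-invariant pseudometrics $\varrho\le d_\D$ on $G$ whose restrictions to finite sets embed isometrically into $L^1$. It is convex, and compact under pointwise convergence. A separable pseudometric space embeds isometrically into $L^1$ if its finite subsets do \cite{BDK}. So it suffices to find $\varrho\in\mathcal P$ with $\varrho(e,\exp Z)\gtrsim\Psi_N(Z)$ for all $Z$ in the range of the theorem.

By compactness and the minimax theorem, it is enough to show that for every finitely supported probability measure $m$ on that range, some $\varrho\in\mathcal P$ satisfies $\int\varrho(e,\exp Z)\Psi_N(Z)^{-1}\,dm(Z)\gtrsim1$. We will produce, for each such $m$ and each compact $E\subset G$, a random smooth function $f_0$ with
\begin{equation}\label{eq:goal}
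\E|\nabla f_0(x)|\le2\quad(x\in G),\qquad\qquad
\int\frac{\E|\Delta_{\exp Z}f_0(x)|}{\Psi_N(Z)}\,dm(Z)\gtrsim1\quad(x\in E).
\end{equation}
This suffices. Indeed, let $E$ run through a right F{\o}lner sequence of the amenable group $G$. Any pointwise cluster point of the pseudometrics
\[
(x,x')\longmapsto\frac1{2\mu(E)}\int_E\E|f_0(zx)-f_0(zx')|\,d\mu(z)
\]
is left-invariant, and hence is an element of $\mathcal P$ with the required property.

We now fix the parameters. Let $\rho_n=2^{21n}(16N)^{2s}$. By Lemma \ref{lem:uniform}(4) there is $A_0=A_0(G)\ge1$ such that
\begin{equation}\label{eq:A0}
U\approx_{16N}\D\quad\text{and}\quad|Z|_U>A_0\rho_n\quad\Longrightarrow\quad d_U(e,\exp Z)\ge12\rho_n.
\end{equation}
With $\nu=\dim\g$, put
\[
\varepsilon=\frac1{4\nu},\quad\lambda=\frac\varepsilon{32},\quad\kappa=\frac\varepsilon{128},\quad
A_1=\frac{(k+1)A_0}\lambda,\quad A_2=\frac{8kA_1}\varepsilon,\quad A=3\nu A_2.
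\]
Take $C\ge2A\cdot16^{2s}$ in the theorem. By \eqref{eq:trivial}, the support of $m$ is then partitioned by the sets
\[
\mathcal Z_n=\{Z\in\operatorname{supp}m:A\rho_n\le\Psi_N(Z)<A\rho_{n+1}\},\qquad0\le n<N.
\]
For $Z\in\mathcal Z_n$ write $\hat Z=\delta_{1/\rho_n}Z$, so that $\Psi_N(\hat Z)\ge A$. Set
\[
\alpha_n=m(\mathcal Z_n),\qquad\tau_n=\frac18\Big(\frac1N+\sum_l2^{-|n-l|}\alpha_l\Big).
\]
Then $\frac18\max\{\alpha_n,\frac1N\}\le\tau_n\le\frac14$ and $\sum_n\tau_n\le\frac12$, and consecutive ratios of the $\tau_n$ lie in $[\frac12,2]$.

\subsection{Step 3: Peeling}

Call a body $U$ \emph{$n$-large} if
\[
m\{Z\in\mathcal Z_n:|\hat Z|_U>A_1\}\le\varepsilon\alpha_n.
\]
This property passes to larger bodies. Starting from $K_0=\D$, we shave off the caps that are not large. Given $K_n$, let $K_n'$ be the closed convex hull of $(1-\tau_n)K_n$ and of all points $p$ such that $p+\tau_nU\subset K_n$ for some $n$-large $U$. Put
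\[
K_{n+1}=\Big(1-\frac{\alpha_n}{8\tau_n}\Big)K_n+\frac{\alpha_n}{8\tau_n}K_n'.
\]
This is a body, and $(1-\tau_n)K_n\subset K_{n+1}\subset K_n$. Write $h_n=h_{K_n}$, and define $\omega_n(\xi)\in[0,1]$ by $h_{K_n'}(\xi)=(1-\tau_n\omega_n(\xi))h_n(\xi)$. Then
\begin{equation}\label{eq:drop}
h_{n+1}(\xi)=\big(1-\tfrac18\alpha_n\omega_n(\xi)\big)h_n(\xi).
\end{equation}
In particular $\frac78\D\subset K_n\subset\D$, so $W(K_n,\xi,\tau_n)\approx_{16N}\D$. We claim that
\begin{align}
\omega_n(\xi)<\tfrac12&\quad\Longrightarrow\quad W(K_n,\xi,\tau_n)\text{ is $n$-large},\label{eq:large}\\
\omega_n(\xi)>\lambda&\quad\Longrightarrow\quad m\{Z\in\mathcal Z_n:d_{W(K_n,\xi,\tau_n)}(e,\exp Z)\ge12\rho_n\}\ge\varepsilon\alpha_n.\label{eq:small}
\end{align}
If $\omega_n(\xi)<\frac12$, there are an $n$-large $U$ and a point $p$ with $\xi(p)>(1-\tau_n/2)h_n(\xi)$ and $p+\tau_nU\subset K_n$. Since $U$ is symmetric, $p+\tau_nU\subset\Cp(K_n,\xi,\tau_n)$. This gives \eqref{eq:large}. If $\omega_n(\xi)>\lambda$, the centroid of $\Cp(K_n,\xi,\lambda\tau_n)$ is not in $K_n'$. By parts (5) and (1) of Lemma \ref{lem:caps}, the body $\frac\lambda{k+1}W(K_n,\xi,\tau_n)$ is then not $n$-large. Together with \eqref{eq:A0} and the choice of $A_1$, this gives \eqref{eq:small}.

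The definition of $\Psi_N$ forces the peeling to make definite progress in some direction.

\begin{lemma}\label{lem:progress}
There is a unit $\xi^*\in V^*$ with $\sum_n\alpha_n\omega_n(\xi^*)\ge\varepsilon/2$.
\end{lemma}

\begin{proof}
Suppose not. Let $\bar K=\sum_n\alpha_nK_n\subset\D$ and $\bar W_\xi=W(\bar K,\xi,1/N)$. Fix $\xi\ne0$, and abbreviate $W^n=W(K_n,\xi,\tau_n)$. By \eqref{eq:large} and Markov's inequality, $W^n$ is $n$-large except for a set of indices of $\alpha$-weight at most $\varepsilon$.

Since $\tau_n\ge1/(8N)$, parts (1) and (2) of Lemma \ref{lem:caps} give $\sum_n\alpha_nW^n\subset8\bar W_\xi$. By Auerbach's lemma there are $\eta_1,\dots,\eta_k\in V^*$ with $h_{\bar W_\xi}(\eta_l)=1$ and $\|u\|_{\bar W_\xi}\le\sum_l|\eta_l(u)|$ for all $u\in V$. The numbers $R_n=\sum_lh_{W^n}(\eta_l)$ satisfy $W^n\subset R_n\bar W_\xi$ and $\sum_n\alpha_nR_n\le8k$. So $R_n\le8k/\varepsilon$ except for another set of indices of weight at most $\varepsilon$. It follows that
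\begin{equation}\label{eq:mass}
m\{Z:\hat Z\notin P_\xi\}\le3\varepsilon,\qquad\text{where }P_\xi=\{Z\in\g:|Z|_{\bar W_\xi}\le A_2\}.
\end{equation}

The $P_\xi$ are bodies in $\g$. They contain a common neighborhood of $0$, because $\bar W_\xi\supset\bar K$, so the union of their polars is bounded. Choose $\nu$ functionals in this union whose determinant is, in absolute value, at least half of the supremum; say they lie in the polars of $P_{\xi_1},\dots,P_{\xi_\nu}$. By Cramer's rule, every functional in the union is a linear combination of them with coefficients in $[-2,2]$. Therefore
\[
P_{\xi_1}\cap\dots\cap P_{\xi_\nu}\subset2\nu P_\xi\qquad\text{for all }\xi\ne0.
\]
Since $3\varepsilon\nu<1$, by \eqref{eq:mass} some $Z\in\operatorname{supp}m$ has $\hat Z$ in this intersection. Then $|\hat Z|_{\bar W_\xi}\le2\nu A_2<A$ for all $\xi$, which contradicts $\Psi_N(\hat Z)\ge A$.
\end{proof}

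\subsection{Step 4: Proof of \eqref{eq:goal}}

Apply Proposition \ref{prop:bumps} to the data above. Fix $x\in G$, and write
\[
e_n=\E\,h_n(\nabla f_n(x)),\qquad H_n=H_n(x),\qquad\omega_n=\omega_n(\nabla f_{n+1}(x)).
\]
By \eqref{eq:cost} and \eqref{eq:drop},
\begin{equation}\label{eq:recursion}
e_n\le(1+\kappa\tau_n)\E H_n,\qquad\E H_n=e_{n+1}+\tfrac18\alpha_n\E[\omega_nH_n].
\end{equation}
Since $e_N\le1$ and $\omega_n\le1$, all the numbers $e_n$ and $\E H_n$ are at most
\[
\prod_n\frac{1+\kappa\tau_n}{1-\alpha_n/8}\le\frac87\exp(\kappa/2)\le2.
\]
As $e_0=\E|\nabla f_0(x)|$, this proves the first half of \eqref{eq:goal}.

By Jensen's inequality $e_0\ge|\xi^*|=1$. By Lemma \ref{lem:progress} and \eqref{eq:drop}, $e_N=h_N(\xi^*)\le\exp(-\varepsilon/16)\le1-\varepsilon/32$. Summing \eqref{eq:recursion}, we find
\[
\frac\varepsilon{32}\le e_0-e_N\le\kappa+\frac\lambda4+\frac18\sum_n\alpha_n\E\big[H_n\1_{\{\omega_n>\lambda\}}\big].
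\]
Since $\kappa+\lambda/4=\varepsilon/64$, the last sum is at least $\varepsilon/8$. Now let $x\in E$. We have $\Psi_N(Z)\lesssim\rho_n$ on $\mathcal Z_n$, so \eqref{eq:gain} and \eqref{eq:small} give
\begin{align*}
\int\frac{\E|\Delta_{\exp Z}f_0(x)|}{\Psi_N(Z)}\,dm(Z)
&\gtrsim\sum_n\E\Big[H_n\cdot m\{Z\in\mathcal Z_n:d_{W_n(x)}(e,\exp Z)\ge12\rho_n\}\Big]\\
&\ge\varepsilon\sum_n\alpha_n\E\big[H_n\1_{\{\omega_n>\lambda\}}\big]\ge\frac{\varepsilon^2}8.
\end{align*}
This proves \eqref{eq:goal}, and with it Theorem \ref{thm:embed}.\qed

\section{Derivation of Theorems \ref{thm:quarter}, \ref{thm:main}, \ref{thm:vh} and \ref{thm:exponent}}\label{sec:derive}

From now on constants may depend on $G$, $\Gamma$, $v$ and $q$. The left-invariant geodesic distances $d_G$ and $d_\D$ are quasi-isometric, so Lemma \ref{lem:uniform}(4) gives
\[
d_G(e,\exp Z)+1\asymp d_\D(e,\exp Z)+1\asymp|Z|_\D+1.
\]
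By mollification, Theorem \ref{thm:cap} and any valid case of \eqref{eq:vh} extend to compactly supported Lipschitz functions. The following standard cutoff argument (compare \cite[Section 4]{Ryo}) produces such functions from maps into $L^1$.

\begin{lemma}\label{lem:scalar}
Let $r\ge1$, and let $F:B_{4r}\to L^1$ satisfy $\|F(x)-F(y)\|_1\le d_G(x,y)+1$. There are finitely many compactly supported Lipschitz functions $f_i:G\to\R$ such that $\sum_i\|Xf_i\|_1\lesssim1$ for every unit $X\in\g$, and
\[
\sum_i\|\Delta_gf_i\|_1\ge\inf_{x\in B_r}\|F(xg)-F(x)\|_1-O(1),\qquad g\in B_r.
\]
\end{lemma}

\begin{proof}
Take a maximal $1$-separated subset of $B_{4r}$ containing $e$. Its image under $F$ is finite, so we may place it isometrically in some $\ell_1^M$, with $F(e)$ at the origin. Interpolating by a Lipschitz partition of unity gives an $O(1)$-Lipschitz map $F':B_{4r}\to\ell_1^M$ with $\|F'(x)-F'(y)\|_1\ge\|F(x)-F(y)\|_1-O(1)$. Multiply $F'$ by a $\frac1r$-Lipschitz cutoff that equals $1$ on $B_{2r}$ and vanishes outside $B_{3r}$. The product is $O(1)$-Lipschitz. Let the $f_i$ be its coordinates divided by $\mu(B_r)$, and use $\mu(B_{3r})\lesssim\mu(B_r)$.
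\end{proof}

We also need the following consequence of \eqref{eq:round}. If $j\ge2$ and $v$ lies in the span of $\D^{(j)}$, then
\begin{equation}\label{eq:onegain}
v\in C_v\sqrt\tau\,W(\D,\xi,\tau)^{(j)},\qquad\xi\ne0,\ 0<\tau\le1.
\end{equation}
Indeed, $v$ is the image of a fixed tensor in $V^{\otimes j}$ under the iterated bracket. Expand this tensor in an orthonormal basis of $V$ with $k-1$ vectors in $\ker\xi$. The coefficients are bounded independently of $\xi$, and each nonzero bracket involves at least one vector of $\ker\xi$. Applying \eqref{eq:onegain} with $j=2$ and projecting to $V_2$, we find $0\ne Z\in V_2$ with $\Psi_N(Z)\lesssim N^{-1/4}$. Hence
\begin{equation}\label{eq:quarter}
\Theta_G(N)\gtrsim N^{1/4}.
\end{equation}
So Theorem \ref{thm:quarter} follows from Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(\mathcal M,d)$ be $G$ or $\Gamma$. We may assume that $r$ is large. By \eqref{eq:trivial}, we may replace $\Theta_G(\log_2r)$ by $\Theta=\Theta_G(N)$ for any $N\asymp\log r$. Note that $\Theta\le2N$.

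\emph{Lower bound.} Suppose that the $r$-ball of $\mathcal M$ embeds into $L^1$ with distortion $D$. Composing with a quasi-isometry and rescaling, we obtain a constant $c>0$ and a map $F:B_{cr}\to L^1$ with
\[
\frac cDd_G(x,y)-O(1)\le\|F(x)-F(y)\|_1\le d_G(x,y)+1.
\]
Let $N=\lfloor\frac13\log_2r\rfloor$. Choose $Z$ with $|Z|_\D=1$, and a body $K\subset\D$, such that $|Z|_{W(K,\xi,1/N)}\lesssim1/\Theta$ for all $\xi$. By Lemma \ref{lem:caps}(2) we may replace $K$ by $(K+\D)/2$, and then $W(K,\xi,1/N)\approx_{2N}\D$.

For $N<n\le2N$ put $g_n=\exp(\delta_{2^n}Z)$. Then $d_G(e,g_n)\asymp2^n\le r^{2/3}$, and Lemma \ref{lem:uniform}(4) gives
\[
d_{W(K,\xi,1/N)}(e,g_n)\lesssim\frac{2^n}\Theta+N^{2s}\lesssim\frac{2^n}\Theta.
\]
Apply Theorem \ref{thm:cap}, with the indices reversed, $\tau_n=1/N$ and $\rho_n$ a constant multiple of $2^nN/\Theta$, to the functions given by Lemma \ref{lem:scalar}. Summing over $i$, we get for a constant $c'>0$
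\[
1\gtrsim\frac\Theta N\sum_{n=N+1}^{2N}2^{-n}\sum_i\|\Delta_{g_n}f_i\|_1\ge\Theta\Big(\frac{c'}D-O(2^{-N})\Big).
\]
Thus $D\gtrsim\Theta$.

\emph{Upper bound.} Let $N=\lceil2\log_2r\rceil$. Compose the map of Theorem \ref{thm:embed} with a quasi-isometry $\mathcal M\to G$. Restrict the result to a net and interpolate by a Lipschitz partition of unity, which changes it by $O(1)$. Since $\Psi_N(Z)\ge|Z|_\D/\Theta$, we obtain an $O(1)$-Lipschitz map $F_1:\mathcal M\to L^1$ with
\[
\|F_1(x)-F_1(y)\|_1\gtrsim\frac{d(x,y)}\Theta\qquad\text{whenever }N^{2s+2}\le d(x,y)\le2r.
\]
For the remaining scales we use the last corollary of \cite[Appendix C]{Ryo}: if $\mathcal M$ is doubling and its unit balls embed into $L^1$ with bounded distortion, then for every $R\ge2$ there is an $O_{\mathcal M}(\sqrt{\log R})$-Lipschitz map $F_2:\mathcal M\to L^1$ that does not contract any distance at most $R$. Take $R=N^{2s+2}$. On the $r$-ball, the map $\Theta F_1\oplus F_2$ has distortion $O(\Theta+\sqrt{\log N})$, which is $O(\Theta)$ by \eqref{eq:quarter}.
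\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vh}]
Let $q=2j$. By \eqref{eq:onegain} and Lemma \ref{lem:uniform}(3),
\begin{equation}\label{eq:power}
d_{W(\D,\xi,\tau)}(e,\exp(tv))\le C\tau^{1/q}t^{1/j},\qquad t>0,\ \xi\ne0,\ 0<\tau\le1.
\end{equation}
For $n\in\mathbb Z$, let $g_n$ maximize $\|\Delta_gf\|_1$ among the elements $g=\exp(tv)$ with $4^n\le t^{1/j}\le4^{n+1}$, and put $a_n=4^{-n}\|\Delta_{g_n}f\|_1$. It suffices to show, for every finite interval $I\subset\mathbb Z$, that $S=(\sum_{n\in I}a_n^q)^{1/q}\lesssim\|\nabla f\|_1$. Assume $S>0$, and for $n\in I$ set
\[
\tau_n=\frac13\sum_{l\in I}2^{-|n-l|}(a_l/S)^q,\qquad\rho_n=C4^{n+1}\tau_n^{1/q-1}.
\]
Then $\sum_n\tau_n\le1$. Also $\tau_{n+1}\le2\tau_n$, so $\rho_{n+1}\ge2\rho_n$. By \eqref{eq:power}, Theorem \ref{thm:cap} applies with $K=\D$ and the indices reversed. It gives
\[
\|\nabla f\|_1\gtrsim\sum_{n\in I}\tau_n^{1-1/q}a_n\ge\frac13\sum_{n\in I}(a_n/S)^{q-1}a_n=\frac S3.\qedhere
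\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exponent}]
Assume \eqref{eq:vh}, and let $N$ be a large integer. Apply Lemma \ref{lem:scalar}, with a sufficiently large $r$, to a constant multiple of the map of Theorem \ref{thm:embed}. Since $\Psi_N(tv)=t^{1/s}\Psi_N(v)\gtrsim t^{1/s}/N$, we get
\[
\sum_i\|\Delta_{\exp(tv)}f_i\|_1\gtrsim t^{1/s}\Psi_N(v)\qquad\text{whenever }2^{N/2}\le t^{1/s}|v|_\D\le2^N.
\]
This range of $t$ has $\frac{dt}t$-measure $\asymp N$. Summing \eqref{eq:vh} over the $f_i$ and using Minkowski's inequality gives $N^{1/q}\Psi_N(v)\lesssim1$.

Conversely, assume $\Psi_N(v)\lesssim N^{-1/q}$, and define $g_n$ and $a_n$ as in the previous proof, with $j=s$. Since $U^{(s)}=U^{[s]}$, Lemma \ref{lem:uniform}(3) gives $d_U(e,g_n)\lesssim4^n|v|_U$ for every body $U$ and every $n\in\mathbb Z$. Given any $N$ distinct indices, apply Theorem \ref{thm:cap} with a body $K$ that is nearly optimal for $\Psi_N(v)$, with $\tau_n=1/N$, and with $\rho_n$ a constant multiple of $4^nN\Psi_N(v)$. It shows that the average of $a_n$ over these indices is $O(N^{-1/q}\|\nabla f\|_1)$. So the $N$th largest $a_n$ obeys this bound, and $\|(a_n)\|_{\ell_{q'}}\lesssim_{q'}\|\nabla f\|_1$ for all $q'>q$.
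\end{proof}

\section{Proof of Theorem \ref{thm:engel} and Corollary \ref{cor:exponents}: caps in the plane}\label{sec:examples}

Let $V$ be the plane with orthonormal basis $X,Y$, and put $\xi_\theta(aX+bY)=a+\theta b$. We may assume that $N$ is large. Lower bounds for $\Psi_N$ come from the fact that a convex function cannot bend much on each of many disjoint intervals.

\begin{lemma}\label{lem:plane}
Let $(\theta_i-\ell_i,\theta_i+\ell_i)$ be finitely many disjoint intervals with $|\theta_i|\le1$ and $\sum_i1/\ell_i\ge N$. For every body $K\subset\D$ there is an index $i$ such that all $u=aX+bY$ and $u'$ in $W(K,\xi_{\theta_i},1/N)$ satisfy
\[
|\xi_{\theta_i}(u)|\le2,\qquad|a|\le2+\frac{6|\theta_i|}{\ell_i},\qquad|\det(u,u')|\le\frac{24}{\ell_i}.
\]
\end{lemma}

\begin{proof}
The function $H(\theta)=h_K(\xi_\theta)$ is convex and $1$-Lipschitz, and $H(\theta_i)\le2$. Let $D_i=H(\theta_i+\ell_i)+H(\theta_i-\ell_i)-2H(\theta_i)$. Then $D_i/\ell_i$ is at most the increase of $H'$ on the $i$th interval, so $\sum_iD_i/\ell_i\le2$. Choose $i$ with $D_i\le2/N$.

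Write $u=N(p-p')$ with $p,p'\in\Cp(K,\xi_{\theta_i},1/N)$. Then $|\xi_{\theta_i}(u)|\le H(\theta_i)\le2$, and
\[
2H(\theta_i)+D_i\ge\xi_{\theta_i+\ell_i}(p)+\xi_{\theta_i-\ell_i}(p')\ge2\Big(1-\frac1N\Big)H(\theta_i)+\frac{\ell_ib}N.
\]
So $b\le6/\ell_i$, and by symmetry $|b|\le6/\ell_i$. The other two claims follow from the decomposition $u=\xi_{\theta_i}(u)X+b(Y-\theta_iX)$.
\end{proof}

\subsection{Model filiform groups}

Take $Y=Y_1$ and $V_j=\R Y_j$ for $j\ge2$. For $u_l=a_lX+b_lY$ we have
\begin{equation}\label{eq:filiform}
[u_1,[u_2,\dots,[u_{j-1},u_j]]]=a_1\cdots a_{j-2}\det(u_{j-1},u_j)\,Y_j.
\end{equation}

\begin{proposition}\label{prop:filiform}
If $s\ge3$, then $\Psi_N(Y_3)\asymp(\log N/N)^{1/3}$. For $2\le j\le s$ with $j\ne3$, we have $\Psi_N(Y_j)\gtrsim N^{-1/4}$.
\end{proposition}

\begin{proof}
By \eqref{eq:filiform}, every family of intervals as in Lemma \ref{lem:plane} gives
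\[
\Psi_N(Y_j)^j\gtrsim\min_i\ell_i\Big(1+\frac{|\theta_i|}{\ell_i}\Big)^{2-j}.
\]
For $j=2$, divide $(0,1)$ into $\lceil\sqrt N\rceil$ equal intervals. For $j\ge4$, use the single interval $(-1/N,1/N)$. For $j=3$, let $\varepsilon=\frac1N\sum_{i\le N^{1/4}}\frac1i\asymp\frac{\log N}N$, and take $\theta_i=\varepsilon i^2$ and $\ell_i=\varepsilon i$ for $1\le i\le N^{1/4}$. These intervals are disjoint, $\sum_i1/\ell_i=N$, and the minimum above is at least $\varepsilon/2$. This proves all the lower bounds.

For the upper bound we use a sum of ellipses of all dyadic eccentricities. Let $L=\lceil\log_2N\rceil$, and let $M$ be the largest integer with $2^M\le N/L$. Put
\[
T_l(aX+bY)=2^{-l}aX+bY,\qquad K=\frac12\D+\frac1{2L}\sum_{l=0}^MT_l\D\subset\D.
\]
Given a unit $\xi\in V^*$, let $l$ be the least index in $\{0,\dots,M\}$ with $2^{-l}|\xi(X)|\le|\xi(Y)|$, or $l=M$ if there is none. Set $\eta=\xi\circ T_l$ and $\sigma=2^lL/(3N)\le\frac13$. Then $|\eta|\le3\cdot2^{-l}$, so the summand $K'=\frac1{2L}T_l\D$ satisfies $\sigma h_{K'}(\xi)\le\frac1{2N}\le\frac1Nh_K(\xi)$. Hence a translate of $\Cp(K',\xi,\sigma)$ lies in $\Cp(K,\xi,1/N)$, and
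\[
W(K,\xi,1/N)\supset N\sigma W(K',\xi,\sigma)=\tfrac16\,2^lT_l\,W(\D,\eta,\sigma).
\]

We claim that $Y_3/(6\sigma)\in W(\D,\eta,\sigma)^{[3]}$. If $|\eta(X)|\le|\eta(Y)|$, a unit vector $u\in\ker\eta$ has $X$-coordinate at least $1/\sqrt2$ in absolute value. The claim then follows from \eqref{eq:round} and \eqref{eq:filiform}, with $u_1=u_2=u/\sqrt\sigma$ and $u_3$ a unit vector orthogonal to $u$. Otherwise $l=M$, so $\sigma\ge\frac16$, and the claim follows from $Y_3\in\D^{[3]}$.

By \eqref{eq:filiform}, the map $2^lT_l$ multiplies brackets of length three by $2^l$. So $W(K,\xi,1/N)^{[3]}$ contains $6^{-4}2^l\sigma^{-1}Y_3=6^{-4}(3N/L)Y_3$ for every $\xi$. Thus $\Psi_N(Y_3)^3\lesssim L/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:engel}]
In any group we have $\Psi_N(Z)\ge\max_j\Psi_N(Z_j)$. Also $\Psi_N(Z_1)\ge|Z_1|_\D$, because $|\xi|$ bounds $\xi$ on $W(K,\xi,1/N)$ when $K\subset\D$. So Proposition \ref{prop:filiform} gives $\Theta_G(N)\asymp(N/\log N)^{1/3}$. Now apply Theorem \ref{thm:main}.
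\end{proof}

\subsection{The critical exponents}

\begin{proof}[Proof of Corollary \ref{cor:exponents}]
In the Engel group $\g^3=\R Y_3$. By Proposition \ref{prop:filiform}, $N^{1/q}\Psi_N(Y_3)$ is bounded exactly when $q>3$. Theorem \ref{thm:exponent} gives the first assertion.

In the free metabelian Lie algebra of rank $2$ and step $s$, the space $\g^s$ is identified with the homogeneous polynomials of degree $s-2$ on $V^*$ by
\[
[u_1,[u_2,\dots,[u_{s-1},u_s]]](\xi)=\xi(u_1)\cdots\xi(u_{s-2})\det(u_{s-1},u_s).
\]
Given $0\ne v\in\g^s$, choose an interval in $(0,1)$ on which $|v(\xi_\theta)|\gtrsim1$, and divide it into $\lceil\sqrt N\rceil$ equal parts. For each body $K\subset\D$, Lemma \ref{lem:plane} gives a point $\theta$ of this interval such that every polynomial in $W(K,\xi_\theta,1/N)^{[s]}$ is $O(\sqrt N)$ at $\xi_\theta$. Hence $\Psi_N(v)\gtrsim N^{-1/(2s)}$, and the reverse inequality holds by \eqref{eq:onegain}. By Theorem \ref{thm:exponent}, inequality \eqref{eq:vh} fails for $q<2s$ and holds for $q>2s$. It holds for $q=2s$ by Theorem \ref{thm:vh}.
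\end{proof}

\begin{remark}\label{rem:heis}
For $s=2$ the last example is $\mathbb H^3$, and we recover the exponent $4$ and the distortion $(\log r)^{1/4}$ of \cite{NY22}. In $\mathbb H^{2m+1}$ with $m\ge2$, every real hyperplane of $V=\mathbb C^m$ contains a complex line. So \eqref{eq:onegain} holds for central $v$ with $\tau$ in place of $\sqrt\tau$. This gives $\Theta_G(N)\gtrsim\sqrt N$, and the proof of Theorem \ref{thm:vh} goes through with $q=2$. These are the bounds of \cite{NY18}.
\end{remark}

\begin{thebibliography}{EGLNN23}

\bibitem[Ass83]{Ass} P. Assouad, \emph{Plongements lipschitziens dans $\R^n$}, Bull. Soc. Math. France 111 (1983).

\bibitem[BB03]{BB} J. Bourgain and H. Brezis, \emph{On the equation $\operatorname{div}Y=f$ and application to control of phases}, J. Amer. Math. Soc. 16 (2003).

\bibitem[BDK66]{BDK} J. Bretagnolle, D. Dacunha-Castelle and J.-L. Krivine, \emph{Lois stables et espaces $L^p$}, Ann. Inst. H. Poincar\'e Sect. B 2 (1966).

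\bibitem[CK10]{CK} J. Cheeger and B. Kleiner, \emph{Differentiating maps into $L^1$, and the geometry of BV functions}, Ann. of Math. 171 (2010).

\bibitem[CKN11]{CKN} J. Cheeger, B. Kleiner and A. Naor, \emph{Compression bounds for Lipschitz maps from the Heisenberg group to $L_1$}, Acta Math. 207 (2011).

\bibitem[EGS26]{EGS} N. Eldredge, M. Gordina and L. Saloff-Coste, \emph{Uniform doubling for nilpotent Lie groups}, arXiv:2611.39365.

\bibitem[EGLNN23]{EGLNN} S. Eriksson-Bique, C. Gartland, E. Le Donne, L. Naples and S. Nicolussi-Golo, \emph{Nilpotent groups and bi-Lipschitz embeddings into $L^1$}, Int. Math. Res. Not. (2023); arXiv:2112.11402.

\bibitem[ELR70]{ELR} G. Ewald, D. G. Larman and C. A. Rogers, \emph{The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space}, Mathematika 17 (1970).

\bibitem[Gro81]{Gro} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).

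\bibitem[H\"or83]{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem[LN14]{LN} V. Lafforgue and A. Naor, \emph{Vertical versus horizontal Poincar\'e inequalities on the Heisenberg group}, Israel J. Math. 203 (2014).

\bibitem[NY18]{NY18} A. Naor and R. Young, \emph{Vertical perimeter versus horizontal perimeter}, Ann. of Math. 188 (2018).

\bibitem[NY22]{NY22} A. Naor and R. Young, \emph{Foliated corona decompositions}, Acta Math. 229 (2022).

\bibitem[Orn62]{Orn} D. Ornstein, \emph{A non-inequality for differential operators in the $L_1$ norm}, Arch. Rational Mech. Anal. 11 (1962).

\bibitem[Ryo22]{Ryo} S.-Y. Ryoo, \emph{Quantitative nonembeddability of groups of polynomial growth into uniformly convex spaces}, arXiv:2207.11305 (revised version).

\bibitem[Tao21]{Tao} T. Tao, \emph{Embedding the Heisenberg group into a bounded-dimensional Euclidean space with optimal distortion}, Rev. Mat. Iberoam. 37 (2021).

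\bibitem[Uch82]{Uch} A. Uchiyama, \emph{A constructive proof of the Fefferman--Stein decomposition of $\mathrm{BMO}(\R^n)$}, Acta Math. 148 (1982).

\end{thebibliography}

\end{document}
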